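# Equivalence of polyregular transformations of forests and words is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boiret, Piórkowski and Schmude decided equivalence of MSO transformations of forests using contexts with boundedly many holes. They also showed that unrestricted substitution makes their polynomial method undecidable. MSO transformations are the MSO interpretations of dimension one. We prove that, for ordered outputs, equivalence is decidable in every dimension. In particular, equivalence of polyregular word functions is decidable, which answers a question of Bojańczyk from 2018. We also show that the register automaton theorem for unordered forests cannot be extended to contexts with arbitrarily many holes: a single substitution already makes equivalence undecidable.

## 1. Introduction

### Previous results

In dimension one, Engelfriet and Maneth [8] decided equivalence of MSO transformations with word or ordered tree output. Boiret, Piórkowski and Schmude [2] decided functionality and equivalence for unordered forest output, and more generally for register automata over unordered contexts with boundedly many holes. They proved undecidability for register automata over $\mathbb Q[x]$ with substitution. They left general forest contexts open and asked for other decidable restrictions on substitution.

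Schmude [12] found two such restrictions: substitution of independently generated values, and substitutions that induce simultaneous field automorphisms. He also showed that one dependent substitution is undecidable over $\mathbb Z[x]$.

Copyful word-valued register automata without substitution have decidable equivalence [13], but they do not compute all polyregular functions [10].

For interpretations of arbitrary dimension, decidability was known for numerical outputs [7], and for first-order interpretations between unordered trees of bounded height [6]. Word-to-word MSO interpretations are exactly the polyregular functions [5]. Their equivalence problem was posed in [3], and was still listed as open in April and November 2026 [4, 14].

### New results

Inputs are finite trees over a ranked alphabet $\Sigma$. An *MSO interpretation of dimension $k\ge1$* with output in $\Gamma^*$ consists of a finite set of tags and MSO formulas $\varphi_{c,\gamma}(\mathbf x)$ and $\psi_{c,c'}(\mathbf x,\mathbf y)$. Here $c,c'$ are tags, $\gamma\in\Gamma$, and $\mathbf x,\mathbf y$ are $k$-tuples of node variables. The output has a position $(c,\mathbf x)$ with label $\gamma$ whenever $\varphi_{c,\gamma}(\mathbf x)$ holds. Labels must be unique, and the formulas $\psi$ must define a strict linear order on the positions.

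**Theorem 1.** Given two MSO interpretations from trees to words, of arbitrary dimensions, one can decide whether they agree on every input.

**Corollary 2.**

1. Equivalence of polyregular functions is decidable.
2. Consider MSO interpretations of any dimension, with set parameters and an MSO domain, from ordered or unordered forests to ordered forests. Outputs are given by their ancestor relation and document order. Functionality is decidable, and so is equivalence of functional interpretations.
3. Equivalence is decidable for the closure of the word-valued or ordered-forest-valued MSO transformations under the substitution $(f,g)\mapsto\big(t\mapsto f(t)[\circ:=g(t)]\big)$, with no bound on the number of holes.

*Proof.* Item 1 follows because polyregular functions are effectively MSO interpretations [3, 5].

For item 2, encode input forests as binary trees and output forests as bracket words. Domains are regular and can be compared. Add two independent choices of parameters to the input labels, and apply Theorem 1 with both outputs made empty unless both choices are admissible.

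For item 3, a position of $f(t)[\circ:=g(t)]$ is either a non-hole position of $f(t)$, or a hole of $f(t)$ paired with a position of $g(t)$. So interpretations are closed under substitution. ∎

**Theorem 3.** Equivalence is undecidable for deterministic register automata over unordered forest contexts with one variable $\circ$ that may occur arbitrarily often. This holds for word inputs, with substitution used only once, in the output function.

Theorem 3 moves the undecidability results of [2, 12] from polynomials to the forest algebra itself.

Theorem 1 needs ordered outputs, so it does not subsume the unordered theorem of [2]. We do not settle unordered outputs in higher dimension or equivalence of macro tree transducers, and we obtain no complexity bound.

### Method

Section 2 reduces Theorem 1 to finitely many input patterns with integer exponents. Section 3 expresses the outputs on a pattern by nested loops. Section 4 gives a sound, recursively enumerable calculus for identities between loops, and Section 5 proves it complete.

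The use of Zariski closures and exterior powers is inspired by [9]. Section 4 uses the classical Magnus embedding. Comparing words through all finite monoids, as in Section 5, is the viewpoint of profinite semigroup theory.

Apart from textbook facts, the proof of Theorem 1 uses one result.

**Theorem (Pakhomov and Zapryagaev [11]).** Every linear order definable in $(\mathbb Z,<,+)$ has a definable embedding into $\mathbb Z^n$ with the lexicographic order, for some $n$.

## 2. Finitely many test patterns

### Counting automata and patterns

In this section a *context* is a tree with exactly one hole. Fix $D\ge1$. A *counting automaton* is a complete deterministic bottom-up automaton over $\Sigma\times2^{\{1,\dots,D\}}$, with states $Q$ and transitions $\delta$. The second component of a label says which of $D$ variables are placed at the node.

The *type* of a tree is its state when no variable is placed. The type of a context is the corresponding map $Q\to Q$, identified with its 0/1 matrix.

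For $0\le j\le D$, let $\Lambda_j$ be $\mathbb C[\varepsilon_1,\dots,\varepsilon_D]$ modulo all $\varepsilon_i^2$ and all monomials of degree greater than $j$. Write $\varepsilon_S=\prod_{i\in S}\varepsilon_i$. Interpret a letter $a$ of rank $r$ as the multilinear operation on $\Lambda_j^Q$ given by
$$(q_1,\dots,q_r)\longmapsto\sum_S\varepsilon_S\,\delta_{(a,S)}(q_1,\dots,q_r).$$
This assigns a vector $\mu_j(t)$ to each tree and a matrix $\mu_j(u)$ to each context. The coefficient of $\varepsilon_Sq$ in $\mu_j(t)$ counts the placements of the variables in $S$ that lead to state $q$.

Let $\mathfrak n$ be the set of matrices whose entries have no constant term, so that $\mathfrak n^{j+1}=0$. If $e$ is an idempotent type and $u\in e+\mathfrak n$, then $(u(u-1))^{j+1}=0$. Choose a rational polynomial $\eta$ that is $0$ modulo $X^{j+1}$ and $1$ modulo $(X-1)^{j+1}$. For $s\in\mathbb C$ put
$$u^{[s]}=\eta(u)\sum_{i\le j}\binom si(u-1)^i .$$
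This is polynomial in $(u,s)$ and has the following properties:

- $u^{[n]}=u^n$ for integers $n>j$.
- $u^{[s]}u^{[s']}=u^{[s+s']}$, so $u^{[0]}$ is an idempotent in $e+\mathfrak n$.
- If $E\in e+\mathfrak n$ is idempotent and $g\in E+E\mathfrak nE$, then $g^{[0]}=E$ and $g^{[1]}=g$.

*Tree patterns* and *context patterns* are built from letters and the hole by composition and by an operation $u\mapsto u^*$. This operation is allowed on context patterns of idempotent type. Each star has its own variable $n\in\mathbb N$, and an *instance* replaces $u^*$ by $n+D+1$ copies of $u$. All instances of a pattern have the same type.

The *closure* of a pattern is the Zariski closure of the $\mu_j$-values of its instances. These values depend polynomially on the exponents. Hence the closure is irreducible and computable, and it contains the values obtained from arbitrary complex exponents $[s]$.

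**Lemma 4.** For every counting automaton and $j\le D$, one can compute finitely many tree patterns whose closures together contain $\mu_j(t)$ for all trees $t$. The same holds for contexts.

*Proof.* **Reductions.** The context statement follows from the tree statement for another automaton, with the same $j$. Treat the hole as a new leaf letter and use states $Q\sqcup Q^Q\sqcup\{\bot\}$, where $\bot$ records several holes or a variable placed on a hole. The old matrix is a linear function of the new vector. A new pattern with type in $Q^Q$ is an old context pattern, because a star never duplicates its hole letter.

It also suffices to prove existence. If finitely many closures contain all values, their union is the Zariski closure of the set of values, so it is preserved by every letter operation. Conversely, a union preserved by all letter operations, including constants, contains all values. Preservation is decidable by elimination, so a suitable family can be found by search.

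We prove existence by induction on $j$, for all automata at once. For $j=0$ there are finitely many values. Let $j\ge1$, and let $\mathcal V$ be a finite family of context patterns that works for $j-1$.

**Stable contexts.** Let $c=2^{\dim_{\mathbb C}\Lambda_j^Q}$ and fix an idempotent type $e$. Call a context *stable* if it is a product of $c$ contexts of type $e$. We claim that its matrix $v$ satisfies
$$v=EvE,\qquad\text{where }E=v^{[0]}.\tag{1}$$

Filter $\Lambda_j^Q$ by degree and diagonalise $e$ on the quotients. All elements of $e+\mathfrak n$ become triangular, with the same diagonal of zeros and, say, $\rho$ ones. Their $(\rho+1)$-st exterior powers are strictly triangular and have size at most $c$. Thus $v$ has rank at most $\rho$. Since $v$ has eigenvalue 1 with multiplicity $\rho$, it vanishes on its generalised kernel. This proves (1).

Let $J_e$ consist of the matrices $z$, homogeneous of degree $j$, with $eze=0$. It is an ideal of $\mathbb C1+\mathbb Ce+\mathfrak n$.

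For $a\in e+\mathfrak n$, the class of $a^{[0]}$ modulo $J_e$ does not depend on the degree-$j$ part of $a$. Indeed, changing that part changes $a^{[0]}$ by some $z$ of degree $j$. Idempotence gives $ez+ze=z$, and hence $eze=0$.

**Covering stable contexts modulo $J_e$.** Fix a context $v_0$ of type $e$ and put $E_0=\mu_j(v_0)^{[0]}$. For a context $u$ of type $e$, put $g_u=E_0\mu_j(u)E_0$. Choose $u_1,\dots,u_m$ so that the irreducible variety
$$Z=\overline{\{g_{u_1}^{[s_1]}\cdots g_{u_m}^{[s_m]}:s_i\in\mathbb C\}}$$
has maximal dimension. Appending a factor $g_u^{[s]}$ gives an irreducible variety containing $Z$, which therefore equals $Z$. So every $g_u$ lies in $Z$. Moreover, $Z$ lies in the closure of the pattern
$$\pi=(v_0^*u_1v_0^*)^*\cdots(v_0^*u_mv_0^*)^*.$$

Let $v$ and $E$ be as in (1), and put $\kappa=EE_0E$. Then $E(E_0vE_0)E=\kappa v\kappa$, so
$$v=\kappa^{[-1]}\,(E_0vE_0)\,\kappa^{[-1]}.$$
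The middle factor lies in $Z$. Modulo $J_e$, the outer factors are polynomial functions of the truncation of $v$ to degree $j-1$. That truncation lies in the closure of some $V\in\mathcal V$ of type $e$. Consequently, in the quotient by $J_e$, the matrix $v$ lies in the Zariski closure of the values of
$$\Pi_V=(V^*v_0^*V^*)^*\,\pi\,(V^*v_0^*V^*)^*.$$

**Covering all trees.** Call an occurrence of a context in a tree $t$ *good* if it is stable, of some type $e$, and has contexts of type $e$ immediately above and below it in $t$. Decompose $t$ into letters and disjoint good occurrences, using as few pieces as possible. The pieces form a skeleton tree.

The height of this skeleton is bounded independently of $t$. Indeed, on a sufficiently long path, Ramsey's theorem gives $c+2$ consecutive contexts of one idempotent type. The middle $c$ of them could be merged into one good occurrence.

The skeleton expresses $\mu_j(t)$ as a multilinear function of the matrices of its good occurrences. Adding $z\in J_e$ to an argument of type $e$ does not change the result. As $z$ has degree $j$, the change is computed by replacing everything else in $t$ by its type, and that computation contains the factor $eze=0$.

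Hence $\mu_j(t)$ lies in the closure of a pattern obtained by putting patterns $\Pi_V$ into the skeleton. There are finitely many such patterns. ∎

### The test family

**Proposition 5.** Given interpretations $f$ and $g$, one can compute finitely many tree patterns such that $f=g$ if and only if $f$ and $g$ agree on all their instances.

*Proof.* Pad both interpretations to dimension $k$, and let $D=2k$. Take a counting automaton that recognises, for both interpretations, the label formulas and the formulas "$(c',\mathbf y)$ is a position preceding $(c,\mathbf x)$". Let $\mathcal U$ be the family of context patterns given by Lemma 4 for $\mu=\mu_D$.

Consider skeletons whose nodes are letters or instances of patterns in $\mathcal U$. The test patterns are those describing skeletons with at most $2k+2$ nodes on each path. Assume that $f$ and $g$ agree on their instances.

Fix $\gamma\in\Gamma$ and $m\ge0$. Number output positions from 0. Let $F(t)$ be the sum of $p^m$ over the $\gamma$-labelled positions $p$ of $f(t)$, minus the same sum for $g(t)$. By Vandermonde's determinant, it suffices to prove $F=0$ for all $\gamma$ and $m$.

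We use induction on the number of nodes in a skeleton for $t$. If the skeleton has a path with more than $2k+2$ nodes, it contains disjoint contexts $u_0,\dots,u_k$, each with at least two skeleton nodes. Regard $F$ as a function of these $k+1$ contexts.

The function $F$ is a sum over tagged $k$-tuples $\mathbf x$ of input nodes, and each tuple avoids some $u_i$. Write $F=F_0+\dots+F_k$ according to the least such $i$. Suppose $\mathbf x$ avoids $u_i$. Then the truth value of its label formula and the number of preceding output positions are both linear functions of $\mu(u_i)$. So, with the other contexts fixed, $F_i$ is a polynomial of degree at most $m+1$ in $\mu(u_i)$.

Every polynomial vanishing on the values of the instances of $\mathcal U$ vanishes at $\mu(u_i)$. By linear duality, there is a finite formal linear combination $\tilde u_i$ of such instances on which every polynomial of degree at most $m+1$ has the same value as on $u_i$.

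Extend $F$ and the $F_i$ multilinearly to formal combinations of contexts. The $i$-th argument below annihilates $F_i$, so
$$F(u_0-\tilde u_0,\dots,u_k-\tilde u_k)=0 .$$
Expanding expresses $F(t)$ as a linear combination of values on smaller skeletons. Thus $F(t)=0$. ∎

## 3. Loop terms

A *term* is a finite, possibly empty, product of letters and loops $\prod_{x<\lambda}t$, where $t$ is a term. The *count* $\lambda$ is a polynomial in parameters and in the variables of enclosing loops. Occurrences of letters are *leaves*, and *depth* means nesting depth of loops.

A term is *affine* if its counts are affine with rational coefficients. It is *valid* at integer parameter values if every count met during execution is a nonnegative integer. It then denotes a word, with each $x$ running through $0,\dots,\lambda-1$.

A *Presburger family* is a Presburger-definable subset of $\mathbb Z^m\times\mathbb Z^n$, with finite fibres over $\mathbb Z^m$ and a definable labelling by a finite alphabet. The word $W(a)$ lists the labels of the fibre over $a$ in lexicographic order. A valid affine term gives such a family: code a position by the successive factor indices and loop values that lead to it, padded with zeros.

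**Lemma 6.** Given a Presburger family, one can compute a finite Presburger partition of $\mathbb Z^m$ and, for each part, a valid affine term that lists the labelled positions of $W(a)$ in order. At each leaf, the listed position is an affine function of the parameters and loop variables.

Moreover, for every morphism $h$ to a finite monoid, $a\mapsto h(W(a))$ is effectively Presburger-definable.

*Proof.* Use induction on $n$; the case $n=0$ is immediate. Treat the first position coordinate $x$ as a parameter and apply the hypothesis. Refine the resulting partition of the pairs $(a,x)$ so that each part determines the $h$-value of the fibre and whether the fibre is empty.

By quantifier elimination, this partition is described by conditions on $a$, congruences modulo some $M$, and comparisons $x\le\theta_i(a)$ with Presburger functions $\theta_i$. Partition the values of $a$ so that the conditions on $a$ are decided, the $\theta_i$ are affine and in a fixed order, and $a$ and the $\theta_i$ have fixed residues modulo $M$.

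Between consecutive thresholds, the part containing $(a,x)$ now depends only on $x\bmod M$. Each bounded range is therefore listed by one loop handling $M$ values of $x$ per iteration, followed by a fixed remainder. The unbounded ranges contribute nothing, because fibres are finite.

The $h$-value of each such loop is a fixed monoid element raised to an affine power. This is Presburger-definable. ∎

Intervals of a Presburger family form a family with extra parameters. Applying the last assertion to prefixes and suffixes shows that **every MSO-definable set of positions of $W(a)$ is uniformly Presburger-definable**.

**Proposition 7.** Theorem 1 reduces to the following *loop problem*: given affine terms $s(\mathbf n)$ and $t(\mathbf n)$, valid on $\mathbb N^m$, decide whether they denote the same word for every $\mathbf n\in\mathbb N^m$.

*Proof.* Fix a test pattern from Proposition 5. Address a node of an instance by a letter occurrence in the pattern and a copy number for each enclosing star.

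The state or state transformation of an instance with $D$ placed variables is a Presburger function of the exponents and addresses. This follows by induction on the pattern: in a power, at most $D$ copies contain variables, and each remaining stretch of copies is either empty or has the fixed idempotent type.

Thus the outputs of $f$ and $g$ form effectively Presburger-definable families of finite labelled linear orders. Apply the theorem of Pakhomov and Zapryagaev to the ordered sum of each family, with the exponent tuples ordered lexicographically. The embeddings can be found by search, since their correctness is a Presburger sentence.

We obtain two Presburger families. Apply Lemma 6, take a common refinement of the two partitions, and write each part as a finite union of linear sets. Parametrising each linear set by some $\mathbb N^m$ gives finitely many instances of the loop problem. ∎

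*Remark.* Corollary 2(1) does not need [11]. A word pattern is already a Presburger family, and polyregular functions are compositions of sequential functions, marked squaring and iterated reverse [3]. All three preserve Presburger families. For sequential functions use Lemma 6. For squaring use pairs of positions. For iterated reverse, code a position $p$ by the start of its block followed by $-p$.

## 4. A calculus for loop identities

Let $K$ be a field of characteristic zero, and consider terms whose counts have coefficients in $K$. Let $\approx$ be the least congruence for concatenation on closed terms that satisfies the rules below. In these rules $c\in K$ is arbitrary, and $\xi\in K$ must be transcendental over the field generated by the coefficients of the one-variable terms involved.

- **(R) Reindexing.** Let $s(\mathbf n),t(\mathbf n)$ be affine terms valid on $\mathbb N^m$. Suppose a Presburger formula defines, for each $\mathbf n\in\mathbb N^m$, a bijection between their positions that preserves order and labels. Then $s(\mathbf c)\approx t(\mathbf c)$ for all $\mathbf c\in K^m$.
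- **(U) Unfolding.** $\prod_{x<c+1}t(x)\approx\big(\prod_{x<c}t(x)\big)\,t(c)$.
- **(S) Specialisation.** If $s(\xi)\approx t(\xi)$, then $s(c)\approx t(c)$.
- **(T) Telescoping.** If $g(\xi)\,t(\xi)\approx g(\xi+1)$, then $g(0)\prod_{x<c}t(x)\approx g(c)$.
- **(C) Cancellation.** If $gs\approx gt$, then $s\approx t$.

**Lemma 8 (soundness).** Let $s,t$ be an instance of the loop problem. If $s(\boldsymbol\tau)\approx t(\boldsymbol\tau)$ for a tuple $\boldsymbol\tau$ algebraically independent over $\mathbb Q$, then the instance is positive.

*Proof.* Assign to each term a noncommutative power series $\sigma(t)$ over $\Gamma$ with constant coefficient 1, whose coefficients are polynomials in the free variables. Put $\sigma(\gamma)=1+\gamma$ and make $\sigma$ multiplicative.

For a loop, put $\sigma(\prod_{x<\lambda}t(x))=P(\lambda)$, where
$$P(0)=1,\qquad P(x+1)=P(x)\,\sigma(t(x)).$$
These equations have a unique solution with polynomial coefficients. It is obtained by induction on word length and summation of polynomials.

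For a valid term denoting $\gamma_1\cdots\gamma_n$, the series is $(1+\gamma_1)\cdots(1+\gamma_n)$. This series determines the word.

Every rule preserves equality of series. For (R), polynomials that agree on $\mathbb N^m$ are equal. Rule (U) holds by definition, and (C) holds because the series are invertible. In (S) and (T), transcendence turns the premise into a polynomial identity. This proves (S). It also proves (T) for $c\in\mathbb N$ by induction, and hence for all $c$.

Equality at $\boldsymbol\tau$ therefore gives $\sigma(s)=\sigma(t)$ identically. So the words agree on $\mathbb N^m$. ∎

Derivations as in Lemma 8 can be enumerated. Each is finite, so it takes place in a finitely generated field. Such fields can be enumerated as fraction fields of quotients of $\mathbb Q[z_1,\dots,z_r]$ by prime ideals. Equality and algebraic independence in them are decidable by elimination. The side condition of (R) is decidable once its formula is supplied.

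Negative instances of the loop problem can also be enumerated, by evaluation. It remains to prove that every positive instance has such a derivation.

## 5. Completeness

### Nonstandard words

Work in a nonprincipal ultrapower, over $\mathbb N$, of the integers and finite words. It is $\aleph_1$-saturated. Write $\mathbb Z^*$ for its integers. In this section, *finite* means standard and *infinite* means nonstandard. *Definable* means Presburger-definable with parameters in $\mathbb Z^*$.

Write $a\equiv b$ if $a$ and $b$ are congruent modulo every finite positive integer. The residues of $a$ modulo finite powers of 2 determine a 2-adic integer $\hat a$. The map $a\mapsto\hat a$ extends to a ring homomorphism $\mathbb Q\otimes\mathbb Z^*\to\mathbb Q_2$. We use the calculus over $K=\mathbb Q_2$.

An interval of infinite length meets every $\equiv$-class, since it contains $N!$ consecutive integers for some infinite $N$. By saturation, $\hat a$ takes uncountably many values on each residue class modulo a finite integer. So within any such interval and residue class, we can choose $a$ with $\hat a$ transcendental over a given countable field.

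An *expression* $s$ is an affine term together with parameter values in $\mathbb Z^*$ at which it is valid. It denotes a nonstandard word. Applying $a\mapsto\hat a$ to its coefficients gives a closed term $\hat s$ over $\mathbb Q_2$.

If two expressions $s,t$ are definably isomorphic, then $\hat s\approx\hat t$. Indeed, the parameter tuples for which both terms are valid and the given formula defines an isomorphism form a semilinear set. Parametrise a linear component whose ultrapower contains our tuple, and apply (R).

An expression *presents* an interval $I$ of $s$ if it is definably isomorphic to $I$. Cutting loops shows that every interval has a presentation of depth at most that of $s$. Write $\langle I\rangle$ for the common $\approx$-class of the terms $\hat u$, where $u$ presents $I$. For adjacent intervals, $\langle IJ\rangle\approx\langle I\rangle\langle J\rangle$.

Call an expression *normal* if every loop contains a leaf and no count is a finite constant. Unrolling from the outside in, and deleting loops without leaves, makes any expression normal. A *box* is a product of intervals of infinite length.

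**Lemma 9.** In a normal expression, the values taken by the variables enclosing any given leaf include a box.

*Proof.* Proceed inwards. Suppose the values of the outer variables include a box. The next count is either an infinite constant or a nonconstant affine function that is nonnegative on this box.

In the second case the count is infinite on the central third of the box, because some coordinate can be moved an infinite distance in a direction that decreases it. In both cases the minimum of the count on the central third is infinite. This gives a box with one more coordinate. ∎

### Periodicity

The next lemma concerns ordinary integers and transfers to $\mathbb Z^*$.

**Lemma 10.** Let $t(a,x)$ be an affine term and $h$ a morphism to a finite monoid $H$. There are $R\ge M\ge1$ with the following property. If $t(a,x')$ is valid whenever $|x'-x|\le R$, then
$$h(t(a,x))=h(t(a,x+M)).$$

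*Proof.* We can replace $M$ by a multiple if we enlarge $R$. So, arguing by induction on depth, it suffices to treat one loop $\prod_{y<\lambda(x)}B(x,y)$. We omit $a$ from the notation.

Let $q$ be the coefficient of $x$ in $\lambda$. Validity at consecutive values of $x$ forces $q\in\mathbb Z$. If $q=0$, apply the hypothesis to $B$ with $y$ as a parameter. Otherwise we may assume $q>0$, by the symmetry $x\mapsto-x$.

Apply the hypothesis three times, with a common period $M_0$:

- to $B(x,y)$ in the variable $x$;
- to $B(x,\lambda(x)-1-y)$ in the variable $x$;
- to $B(x,y)$ in the variable $y$.

Put $M=M_0\,|H|!$ and take $R$ large. Validity at $x-R$ gives $\lambda(x)\ge qR$.

Split the sequence $(h(B(x,y)))_{y<\lambda(x)}$ into two halves. By the first two applications, the sequence for $x+M$ begins with the first half and ends with the second. It has $qM$ extra entries between them.

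By the third application, these entries lie inside a long $M_0$-periodic stretch. They do not change the product, since $u^{|H|}=u^{|H|+|H|!}$ for all $u\in H$. ∎

### The main induction

Write $w\sim w'$ if two nonstandard words satisfy the same MSO sentences, interpreted by transfer. Equivalently, they have the same image under every morphism to a finite monoid.

A *matched factorisation* is a pair of factorisations $w=I_1\cdots I_n$ and $w'=I'_1\cdots I'_n$, with $n$ finite and $I_i\sim I'_i$ for all $i$. By the MSO composition theorem, the two words then satisfy the same MSO statements about these cuts.

If $w\sim w'$, any finite sets of cuts in $w$ and $w'$ can be refined to a matched factorisation. Indeed, the cuts of $w$ can be matched in $w'$ up to any fixed quantifier rank, and hence for all ranks by saturation. Then match the cuts of $w'$ in the same way inside each factor.

**Proposition 11.** If expressions $s$ and $t$ denote words $w\sim w'$, then $\hat s\approx\hat t$.

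*Proof.* Let $d$ and $d'$ be the depths of $s$ and $t$. We use lexicographic induction on $(\max(d,d'),\min(d,d'))$. If either word has finite length, the words are equal and definably isomorphic, and we are done.

**Step 1: one main loop on each side.** Refine the cuts between the top-level factors of $s$ and $t$ to a matched factorisation, and treat each pair separately. This reduces the problem to
$$s=P\Big(\prod_{x<\ell}A(x)\Big)S,\qquad t=P'\Big(\prod_{x<\ell'}A'(x)\Big)S',$$
where $P,A,S$ have depth less than $d$, and $P',A',S'$ have depth less than $d'$.

Call an interval *small* if it meets only finitely many iterations of the main loop, and *large* otherwise. A small interval has a presentation of smaller depth. So the induction hypothesis handles every matched pair with a small member. We may therefore assume:

> $(*)$ Every matched factorisation contains a pair of large intervals.

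In particular, $\ell$ and $\ell'$ are infinite.

A *zone* of $w$ consists of the iterations $R\le x<\ell-R$, for some finite $R$. The *middle* of $w$ is the intersection of its zones. Use the same terms for $w'$. Intervals outside a zone are small. So by $(*)$, any zone of $w$ and any zone of $w'$ contain a large pair of some matched factorisation.

Let $\varphi(z)$ be an MSO formula without parameters. Whether $\varphi$ selects a position in iteration $x$ depends only on the MSO types, of a fixed rank, of that iteration and of the words before and after it. By Lemma 10, and because powers in a finite monoid are ultimately periodic, these types are periodic in $x$ on some zone.

Hence there are two possibilities. Either $\varphi$ selects nothing in some zone, or the iterations containing selected positions have finitely bounded gaps throughout some zone. In the second case call $\varphi$ *recurrent*.

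A large matched pair inside the relevant zones shows that $\varphi$ is recurrent in $w$ if and only if it is recurrent in $w'$. The formula "true" is recurrent.

**Step 2: choosing markers.** The *dimension* of a definable set of positions is the least $e$ such that finitely many affine subspaces of dimension at most $e$ cover it. Nonstandard coefficients are allowed.

Choose a recurrent formula whose selected set in $w$ has the least possible dimension $e$. This set is infinite, so $e\ge1$. Call the positions selected by this formula, in either word, *markers*.

A *block* runs from one marker up to, but not including, the next. Number the blocks of each word from 0. A block whose marker is in the middle is small and lies in the middle.

*Claim A.* If two middle blocks, each from either word, have numbers $l\equiv l'$, then their words are $\sim$-equivalent.

Fix a morphism $h$ to a finite monoid. Colour each marker by the $h$-value of its block, giving the last marker a dummy colour. By Lemma 6, the coloured markers of $w$ are listed by a normal expression. Its depth is at most $e$, because each leaf has an affine position map that is injective on a box (Lemma 9).

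The loops at nesting level $e$ thus have bodies consisting only of leaves. Let $M$ be a common multiple of their body lengths. Let $Y$ be the set of markers of blocks $l$ such that blocks $l$ and $l+M$ exist and have different colours. This set is MSO-definable.

Within a loop at level $e$, markers of $Y$ occur only in the last $M$ iterations. In each of those iterations, the loop variable is an affine function of the outer variables. All other leaves have fewer than $e$ enclosing variables. So $Y$ has dimension less than $e$ in $w$, and by minimality it is not recurrent.

The colours are therefore $M$-periodic on a zone of each word. Take a large matched pair inside these zones. The first $M$ blocks in its two members have the same colours and the same numbers modulo $M$, since these data are MSO-definable from the cuts. So the two periodic colourings coincide. As $h$ was arbitrary, Claim A follows.

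**Step 3: listing the blocks.** Apply Lemma 6 to the blocks of either word, with the marker as a parameter. The markers split into finitely many definable classes, on each of which one affine term presents the block. Refine the classes according to whether the marker lies in the main loop.

Now apply Lemma 6 to any run of consecutive blocks, labelled by these classes, and normalise. We obtain a *listing*: an expression whose leaves enumerate the blocks of the run in order. At a leaf $\beta$ with enclosing variables $\mathbf x$:

- the marker is an affine function of $\mathbf x$;
- the block is presented by an affine term $B_\beta(\mathbf x)$;
- the block number is a polynomial $\nu_\beta(\mathbf x)$ over $\mathbb Q\otimes\mathbb Z^*$, by summation of polynomials.

Substituting the $B_\beta$ for the leaves presents the whole run. The residue of $\nu_\beta(\mathbf x)$ modulo a finite integer depends only on $\mathbf x$ modulo some finite integer, because the denominators of $\nu_\beta$ are finite.

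Take a listing of an infinite run in the middle of $w$. Choose an innermost loop, and fix its outer variables so that its count $N$ is infinite. This gives a finite $r\ge1$, a number $l_0$, and affine terms $B_0(y),\dots,B_{r-1}(y)$ such that $B_i(y)$ presents the middle block numbered $l_0+ry+i$ whenever $0\le y<N$.

For arbitrary $l\in\mathbb Z^*$, write $l=l_0+ry+i$ with $0\le i<r$, and define
$$H(l)=\hat B_i(\hat y),\qquad 
G(l)=\Big(\prod_{x<\hat y}\hat B_0(x)\cdots\hat B_{r-1}(x)\Big)\hat B_0(\hat y)\cdots\hat B_{i-1}(\hat y).$$
Both terms depend only on the $\equiv$-class of $l$. By (U),
$$G(l)H(l)\approx G(l+1).\tag{2}$$

**Step 4: one formula for all blocks.**

*Claim B.* Each word has a zone such that every block $I$ with marker in that zone and number $l$ satisfies $\langle I\rangle\approx H(l)$.

First let $I$ be a middle block, and write $l=l_0+ry+i$. Choose $y'\equiv y$ with $0\le y'<N$. By Claim A, $I$ is $\sim$-equivalent to the block presented by $B_i(y')$. Both blocks are small, so both have presentations of depth less than $\max(d,d')$. The induction hypothesis gives
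$$\langle I\rangle\approx\hat B_i(\hat y')=H(l).$$

Now take a listing of all the blocks of one word. If the markers of a leaf $\beta$ lie in the main loop, their iteration number is an affine function $\iota_\beta(\mathbf x)$. Discard the leaves whose markers lie outside the main loop. Also discard those for which $\iota_\beta$ is a constant at finite distance from an end of the loop. The markers of all discarded leaves avoid some zone.

Each remaining leaf has a box of values whose markers lie in the middle. If $\iota_\beta$ is constant, use the box from Lemma 9. Otherwise use its central third, from which $\iota_\beta$ can move an infinite distance in either direction while remaining an iteration number.

Let $\mathbf x_0$ be any value taken at such a leaf, and let $i$ be the residue of $\nu_\beta(\mathbf x_0)-l_0$ modulo $r$. Choose $\mathbf x_1$ in the middle box with the same residue $i$. We can also make $\hat{\mathbf x}_1$ algebraically independent over $\hat{\mathbf x}_0$ and all coefficients involved. The middle case gives
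$$\hat B_\beta(\hat{\mathbf x}_1)\approx\hat B_i\!\left(\frac{\hat\nu_\beta(\hat{\mathbf x}_1)-\hat l_0-i}{r}\right).$$
Apply (S), one coordinate at a time, to replace $\hat{\mathbf x}_1$ by $\hat{\mathbf x}_0$. This proves Claim B.

**Step 5: multiplying the blocks.**

*Claim C.* If $J$ is the run of blocks $l_1,\dots,l_2-1$ inside a zone from Claim B, then $G(l_1)\langle J\rangle\approx G(l_2)$.

Use induction on the depth of an expression listing the run, which need not be normal. A single leaf is handled by Claim B and (2). The statement is preserved by concatenation, and this also handles loops with finite count.

Consider a loop with infinite count. The block number reached after $x$ iterations is a polynomial $\nu(x)$. Choose a finite $m$ such that $\nu(mx)$ is constant modulo $r$. Group the iterations $m$ at a time, and treat the finite remainder by the induction hypothesis.

The grouped part is presented by $\prod_{x<L}u(x)$ with $L$ infinite. Since $\nu(mx)$ has constant residue modulo $r$, there is a single term $g$ with $G(\nu(mx))=g(\hat x)$ for $0\le x\le L$.

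Choose $0\le x<L$ with $\hat x$ transcendental over the coefficients of $g$ and $\hat u$. The induction hypothesis, applied to the $m$ iterations in group $x$, gives
$$g(\hat x)\,\hat u(\hat x)\approx g(\hat x+1).$$
Rule (T) with $c=\hat L$ proves Claim C.

**Step 6: conclusion.** Choose zones on which Claim B holds and the iterations containing markers have bounded gaps. Refine their endpoints to a matched factorisation. Pairs with a small member are handled by induction.

A large pair lies inside the zones. Cut both members just before their first and last markers. These cuts are MSO-definable from the existing ones, so the resulting pieces are again matched. The end pieces are small.

The remaining pieces $J$ and $J'$ are runs of blocks $l_1,\dots,l_2-1$ and $l'_1,\dots,l'_2-1$. MSO can count markers modulo any finite integer, so $l_1\equiv l'_1$ and $l_2\equiv l'_2$. Claim C gives
$$G(l_1)\langle J\rangle\approx G(l_2)\approx G(l_1)\langle J'\rangle .$$
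By (C), $\langle J\rangle\approx\langle J'\rangle$. Concatenating all the pieces yields $\hat s\approx\hat t$. ∎

**Proof of Theorem 1.** Let $s(\mathbf n),t(\mathbf n)$ be a positive instance of the loop problem. Choose a tuple $\mathbf n$ of nonnegative elements of $\mathbb Z^*$ with $\hat{\mathbf n}$ algebraically independent over $\mathbb Q$. By transfer, the two expressions denote the same word. Proposition 11 gives $s(\hat{\mathbf n})\approx t(\hat{\mathbf n})$.

So every positive instance has a derivation of the kind in Lemma 8. Searching in parallel for such a derivation and for a counterexample decides the loop problem. Proposition 7 completes the proof. ∎

## 6. Unordered contexts with arbitrarily many holes

We prove Theorem 3. The growing zero test comes from [2]. The use of reset counters comes from [12], where it is credited to Lasota and Piórkowski. The new step is to replace multiplication of polynomials by an operation on unordered forests.

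Write $+$ for union of forests and $[n]$ for the forest of $n$ isolated nodes. For distinct labels $a,b,c$, the map $p(x,y)=a(b(x)+c(y))$ is an injective pairing. Call a pair of forests *balanced* if its components are equal. For pairs $U=(U_0,U_1)$ and $V=(V_0,V_1)$, define
$$U\vee V=\big(p(U_0,V_0)+p(U_1,V_1),\ \ p(U_0,V_1)+p(U_1,V_0)\big).$$
There are two ways to match these two-element multisets. One succeeds exactly when $V_0=V_1$, and the other exactly when $U_0=U_1$. So $U\vee V$ is balanced if and only if $U$ or $V$ is balanced. The operation $\vee$ commutes with substitution for $\circ$.

Consider a finite-state machine with $d$ counters. Each transition increments, decrements or resets one counter, and decrementing zero is forbidden. Reachability from $(q_0,\mathbf 0)$ to $(q_f,\mathbf 0)$ is undecidable for these machines [1].

Our automata read a sequence of transitions and use their states to check that it is a control path from $q_0$ to $q_f$. After $m$ transitions, let $c_i\le m$ be the counter values, computed without checking decrements. The registers hold the following data.

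- **Counters.** We store $[m]$ and $z_i=[m-c_i]$. A transition adds $[0]$, $[1]$ or $[2]$ to $z_i$, or resets it to $[m+1]$.
- **An error pair $E$,** initially $([0],[1])$. Before decrementing counter $i$, replace $E$ by $E\vee(z_i,[m])$. Thus $E$ is balanced exactly when a forbidden decrement has occurred.
- **A test pair $T$,** initially $([0],[1])$. At transition $m+1$, combine $T$ by $\vee$ with each pair $(\circ,[dm+j])$ for $0\le j<d$. Thus, after $m$ transitions, $T[\circ:=[n]]$ is balanced exactly when $n<dm$.

None of these updates uses substitution. Two automata with these updates output, respectively, the two components of
$$(E\vee T)[\circ:=z_1+\dots+z_d].$$
The substituted forest is $[dm-\sum_i c_i]$. Hence the outputs differ exactly when the input is a legal run ending with all counters zero. The automata are therefore equivalent if and only if $(q_f,\mathbf 0)$ is unreachable. ∎
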